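# THE 1-COHOMOLOGY GROUP DETERMINES A TREEABLE EQUIVALENCE RELATION UP TO FINITE INDEX

Claude

*Autonomous unpublished manuscript*

**Abstract.** We calculate all Borel homomorphisms from the 1-cohomology group $\mathrm H^1(\mathcal R)$ of an ergodic treeable equivalence relation into the 1-cohomology group of any other ergodic relation. We deduce that, among treeable relations, $\mathrm H^1(\mathcal R)$ determines $\mathcal R$ up to stable orbit equivalence and finite index, and we show that the finite index cannot be removed. In particular, every non-abelian free group has a continuum of strongly ergodic actions whose 1-cohomology groups are pairwise non-isomorphic Polish groups. Among the II$_1$ factors of free, strongly ergodic actions of free groups, the outer automorphism group determines the factor up to amplification and finite index.

## 0. Introduction.

Let $\mathcal R$ be an ergodic, nonsingular equivalence relation with countable classes on a non-atomic standard probability space $(X,\mu)$, for instance the orbit relation of a group action. Its *1-cohomology group* $\mathrm H^1(\mathcal R)$ consists of the measurable cocycles $\mathcal R\to\mathbb T$ modulo coboundaries ([Si],[FM]). It does not change under *stable orbit equivalence*, that is, under isomorphism and restriction to non-null sets. If $\mathcal R$ is measure preserving (m.p.) and strongly ergodic, then $\mathrm H^1(\mathcal R)$ is a Polish group ([Sc]).

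This group has been computed for many actions of rigid groups ([Mo],[PoSa],[Po]). Popa also used it to distinguish a continuum of actions of $H_1*\dots*H_k*\mathbb F_n$, where $k\geq1$ and the $H_i$ are infinite property (T) groups ([Po]). His invariant in this case is the quotient of $\mathrm H^1$ by its connected component. For free actions of the free groups themselves, and more generally for treeable relations, $\mathrm H^1$ is connected and divisible, and this method gives nothing. The known families of orbit inequivalent actions of $\mathbb F_n$ ([GaPo],[Io]) were distinguished by other means. This leaves the problem of deciding what $\mathrm H^1$ remembers about a treeable relation. To our knowledge, it was not known whether it takes more than one value on the free, strongly ergodic actions of free groups.

We solve this problem by showing that $\mathrm H^1(\mathcal R)$ remembers exactly the free abelian group $\mathbb Z[X/\mathcal R]$ on the set of classes, with its measurable structure (Definition 1.4). Call a homomorphism between 1-cohomology groups *Borel* if it is induced by a Borel map on cocycles. For strongly ergodic m.p. relations, Borel is the same as continuous. Call two relations *commensurable* if their restrictions to suitable non-null sets have isomorphic ergodic subrelations of finite index.

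**Theorem.** *Let $\mathcal R$ and $\mathcal S$ be ergodic nonsingular equivalence relations on $(X,\mu)$ and $(Y,\nu)$, with $\mathcal R$ treeable.*

*(i) Every Borel homomorphism $\mathrm H^1(\mathcal R)\to\mathrm H^1(\mathcal S)$ is induced by a unique measurable, nonsingular homomorphism $\mathbb Z[Y/\mathcal S]\to\mathbb Z[X/\mathcal R]$.*

*(ii) If $\mathcal S$ is also treeable, then $\mathrm H^1(\mathcal R)$ and $\mathrm H^1(\mathcal S)$ are Borel isomorphic iff there is an invertible such homomorphism. In this case $\mathcal R$ and $\mathcal S$ are commensurable.*

Thus an abelian group plays, for treeable relations, nearly the role of the full group in Dye's reconstruction theorem ([Dy]). In (ii), commensurability cannot be improved to stable orbit equivalence (Proposition 4.5). Combining the Theorem with uniqueness of Cartan subalgebras ([PV]) and a spectral gap argument from [Io], we obtain:

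**Corollary.** *Let $\Gamma<SL_2(\mathbb Z)$ be a free group of rank $2\leq n\leq\infty$. For a non-empty set of primes $\mathcal P$, let $\Gamma$ act by translations on its closure $K_{\mathcal P}$ in $\prod_{p\in\mathcal P}SL_2(\mathbb Z_p)$. Then the Polish groups $\mathrm H^1(\Gamma\curvearrowright K_{\mathcal P})$ are pairwise non-isomorphic, and so are the Polish groups $\mathrm{Out}(L^\infty(K_{\mathcal P})\rtimes\Gamma)$.*

Section 1 contains the definitions. In Section 2 we describe the homomorphisms of $\mathrm H^1$ which lift to continuous homomorphisms on cocycles, using a theorem of Kwapień. In Section 3 we prove that such a lift always exists. Section 4 contains the proof of the Theorem and the applications.

Lifting theorems were used in a similar way by Kalton and Peck to distinguish quotients of the spaces $L_p$, $0\le p<1$ ([KP]). The idea that a non-Hausdorff cohomology group becomes a fine invariant when only Borel homomorphisms are allowed was developed by Bergfalk, Lupini and Panagiotopoulos ([BLP]).

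## 1. Definition of $\mathrm{Corr}(\mathcal S,\mathcal R)$.

All probability spaces are standard and non-atomic. The letters $\mathcal R,\mathcal S$ denote ergodic, nonsingular, countable Borel equivalence relations on $(X,\mu),(Y,\nu)$. We give $\mathcal R$ its usual measure class, in which a Borel set is null iff its projection to $X$ is null. We use freely the open mapping and closed graph theorems for Polish groups.

*1.1. Groups of functions.* Let $L(X)$ be the group of measurable functions $X\to\mathbb T$, modulo null sets. It is a Polish group for convergence in measure, which is the same as convergence in $\|\cdot\|_2$. Put $P(X)=L(X)/\mathbb T$. By Fubini's theorem, the map $f\mapsto f(x)\overline{f(x')}$ identifies $P(X)$ with the closed subgroup
$$\{g\in L(X\times X)\mid g(x,x')g(x',x'')=g(x,x'')\ \text{a.e.}\}.$$

*1.2. Borel homomorphisms.* Let $\mathrm Z^1(\mathcal R)\subset L(\mathcal R)$ be the closed subgroup of cocycles, and put $\partial f(x,x')=f(x)\overline{f(x')}$ for $(x,x')\in\mathcal R$. By ergodicity, $\partial$ induces a continuous injection $P(X)\to\mathrm Z^1(\mathcal R)$. Its range is $\mathrm B^1(\mathcal R)$, and $\mathrm H^1(\mathcal R)=\mathrm Z^1(\mathcal R)/\mathrm B^1(\mathcal R)$.

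Let $A$ be an abelian Polish group. A homomorphism $\varphi:A\to\mathrm H^1(\mathcal S)$ is *Borel* if it lifts to a Borel map $A\to\mathrm Z^1(\mathcal S)$, not necessarily multiplicative. We denote by $\mathrm{Hom}(\mathrm H^1(\mathcal R),\mathrm H^1(\mathcal S))$ the group of homomorphisms which are Borel on $\mathrm Z^1(\mathcal R)$. A *Borel isomorphism* is one with a Borel inverse. If $\mathcal R,\mathcal S$ are m.p. and strongly ergodic, then the Borel homomorphisms are exactly the continuous ones, by Pettis' theorem and the existence of Borel sections.

We will need two facts.

(a) A continuous homomorphism $A\to\mathrm Z^1(\mathcal S)$ with values in $\mathrm B^1(\mathcal S)$ has the form $\partial\circ\Psi$, for a continuous homomorphism $\Psi:A\to P(Y)$. This follows from the closed graph theorem.

(b) If $\varphi:A\to\mathrm H^1(\mathcal S)$ is Borel, then
$$Z_\varphi=\{(a,c)\in A\times\mathrm Z^1(\mathcal S)\mid\varphi(a)=[c]\}$$
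has a Polish group topology for which both coordinates are continuous.

In the strongly ergodic case (b) is clear, as $Z_\varphi$ is closed. In general, $Z_\varphi$ is the kernel of the Borel homomorphism $(a,c)\mapsto\varphi(a)[c]^{-1}$. By [Lu], preimages of Polishable subgroups under Borel homomorphisms between abelian groups with a Polish cover are Polishable, and this gives (b).

*1.3. Kernels.* Let $\mathbb Z[X]$ be the group of finitely supported functions $X\to\mathbb Z$, with its standard Borel structure. A *kernel from $Y$ to $X$* is a Borel map $Y\ni y\mapsto m_y\in\mathbb Z[X]$ such that, for each null set $N\subset X$, the support of $m_y$ is disjoint from $N$ for a.e. $y$. Kernels which agree a.e. are identified. The formula
$$\langle f,m\rangle(y)=\prod_x f(x)^{m_y(x)}$$
defines a homomorphism $L(X)\to L(Y)$. It preserves a.e. convergence of sequences, so it is continuous.

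For $b\in\mathbb Z[X]$, let $\bar b\in\mathbb Z[X/\mathcal R]$ be obtained by summing $b$ over each $\mathcal R$-class.

*1.4. Definition.* The group $\mathrm{Corr}(\mathcal S,\mathcal R)$ consists of the kernels $m$ from $Y$ to $X$ such that $\bar m_y=\bar m_{y'}$ for a.e. $(y,y')\in\mathcal S$, modulo those for which $\bar m_y=0$ a.e.

Its elements are the measurable, nonsingular homomorphisms $\mathbb Z[Y/\mathcal S]\to\mathbb Z[X/\mathcal R]$ of the Introduction. They are composed by $(n\circ m)_y=\sum_xm_y(x)n_x$, and $x\mapsto\delta_x$ is the identity.

A cocycle $c\in\mathrm Z^1(\mathcal R)$ satisfies the cocycle identity everywhere on an invariant conull set. Let $b\in\mathbb Z[X]$ be supported in this set, with $\bar b=0$. Write $b=\sum_i(\delta_{x_i}-\delta_{x_i'})$ with $(x_i,x_i')\in\mathcal R$, and put $c(b)=\prod_ic(x_i,x_i')$. This does not depend on the decomposition, because $c$ is a coboundary on each single class.

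**1.5. Proposition.** *The formula $(m^*c)(y,y')=c(m_y-m_{y'})$ defines a group homomorphism*
$$\mathrm{Corr}(\mathcal S,\mathcal R)\ni m\mapsto m^*\in\mathrm{Hom}(\mathrm H^1(\mathcal R),\mathrm H^1(\mathcal S)).$$
*It preserves identities, and $(n\circ m)^*=m^*\circ n^*$.*

*Proof.* Since $m$ is a kernel, $c\mapsto m^*c$ is a well defined homomorphism $\mathrm Z^1(\mathcal R)\to\mathrm Z^1(\mathcal S)$. It preserves a.e. convergence of sequences, so it is continuous. It passes to cohomology because $m^*\partial f=\partial\langle f,m\rangle$. If $\bar m_y=0$ a.e., then $m^*c$ is the coboundary of $y\mapsto c(m_y)$. The remaining assertions follow directly from the formulas. $\blacksquare$

## 2. Homomorphisms with a continuous lift.

Kwapień's theorem ([Kw], see also [KPR, Chapter 8]) states that every continuous linear operator $T:L^0(X,\mathbb R)\to L^0(Y,\mathbb R)$ has the form
$$Th(y)=\sum_{j\ge1}g_j(y)h(\sigma_j(y)).$$
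Here the $g_j$ are measurable functions, only finitely many of which are non-zero at a.e. point, and the $\sigma_j$ are measurable maps to $X$ under which null sets have null preimages in $\{g_j\ne0\}$. We need the following multiplicative form.

**2.1. Lemma.** *Every continuous homomorphism $\Theta:L(X)\to L(Y)$ is given by $\Theta(f)=\langle f,m\rangle$, for a unique kernel $m$.*

*Proof.* Let $h\in L^0(X,\mathbb R)$. By Stone's theorem, there is a unique $Th\in L^0(Y,\mathbb R)$ with $\Theta(e^{2\pi ith})=e^{2\pi itTh}$ for all $t\in\mathbb R$. The map $T$ is linear and has closed graph, so it is continuous. Hence $Th(y)=\sum_xm_y(x)h(x)$, where $m$ is a kernel with real coefficients.

For a Borel set $B\subset X$ we have $e^{2\pi i1_B}=1$, so $m_y(B):=\sum_{x\in B}m_y(x)$ is an integer for a.e. $y$. Letting $B$ run over a countable algebra which separates points, we see that $m$ has integer coefficients. Every $f\in L(X)$ has the form $e^{2\pi ih}$, so $\Theta(f)=\langle f,m\rangle$. Uniqueness holds because $\Theta$ determines the functions $y\mapsto m_y(B)$. $\blacksquare$

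**2.2. Lemma.** *For every continuous homomorphism $\Psi:L(X)\to P(Y)$ there is a kernel $m$ from $Y$ to $X$ such that $\Psi(f)=\langle f,m\rangle$ modulo $\mathbb T$, for all $f$.*

*Proof.* View $\Psi$ as a map into $L(Y\times Y)$, and let $n$ be its kernel. By uniqueness in Lemma 2.1, we have $n_{y,y'}+n_{y',y''}=n_{y,y''}$ a.e. So we can fix $y_0$ such that
$$n_{y,y'}=n_{y,y_0}-n_{y',y_0}\quad\text{for a.e. }(y,y').$$
Let $\kappa$ be the finite measure on $X$ obtained by integrating over $y$ the uniform probability measure on the support of $n_{y,y_0}$, taken to be zero if the support is empty. Choose a $\mu$-null Borel set $N$ outside which $\kappa$ is absolutely continuous with respect to $\mu$. Then $m_y=1_{X\setminus N}\,n_{y,y_0}$ is a kernel. Since $n_{y,y'}$ vanishes on $N$ for a.e. $(y,y')$, we get $n_{y,y'}=m_y-m_{y'}$ a.e. $\blacksquare$

*2.3. Treeings.* Assume that $\mathcal R$ is *treeable*: there is a Borel set $E\subset\mathcal R$ of oriented edges which makes a.e. class into a tree. Every function $E\to\mathbb T$ extends uniquely to a cocycle, by multiplying along paths. Thus restriction identifies the Polish groups $\mathrm Z^1(\mathcal R)$ and $L(E)$.

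Let $d:\mathbb Z[E]\to\mathbb Z[X]$ send the edge $(x,x')$ to $\delta_x-\delta_{x'}$. If $k$ is a kernel to $E$, then $dk$ is a kernel to $X$, and
$$\overline{dk}=0,\qquad\langle c,k\rangle=c(dk),\qquad\langle\partial f,k\rangle=\langle f,dk\rangle.$$

**2.4. Proposition.** *Let $\mathcal R$ be treeable. Then $m\mapsto m^*$ is injective on $\mathrm{Corr}(\mathcal S,\mathcal R)$. Its range consists of the homomorphisms induced by continuous homomorphisms $\Phi:\mathrm Z^1(\mathcal R)\to\mathrm Z^1(\mathcal S)$ with $\Phi(\mathrm B^1(\mathcal R))\subset\mathrm B^1(\mathcal S)$.*

*Proof.* Suppose that $m^*$ is trivial on cohomology. By 1.2(a) and Lemma 2.2, there is a kernel $l$ from $Y$ to $E$ with $m^*c=\partial\langle c,l\rangle$ for all $c$. Taking $c=\partial f$ gives $\partial\langle f,m-dl\rangle=1$ for all $f\in L(X)$. Uniqueness in Lemma 2.1, for kernels from $\mathcal S$ to $X$, shows that $y\mapsto m_y-dl_y$ is $\mathcal S$-invariant. It is therefore a.e. constant. A constant kernel is zero, since points are null. Thus $\bar m=\overline{dl}=0$.

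Each $m^*$ has a continuous lift, by the proof of Proposition 1.5. Conversely, let $\Phi$ be as in the statement. By Lemma 2.1, $\Phi(c)=\langle c,k\rangle$ for a kernel $k$ from $\mathcal S$ to $E$. By 1.2(a) and Lemma 2.2, $\Phi(\partial f)=\partial\langle f,m\rangle$ for a kernel $m$ from $Y$ to $X$. Comparing the two expressions for $\Phi(\partial f)$, we get
$$dk_{y,y'}=m_y-m_{y'}\quad\text{for a.e. }(y,y')\in\mathcal S.$$
Hence $\bar m_y=\bar m_{y'}$, and $\Phi(c)=c(dk)=m^*c$. $\blacksquare$

It remains to lift an arbitrary Borel homomorphism $L(E)\to\mathrm H^1(\mathcal S)$. The functions which equal $1$ outside a given small set form a subgroup of $L(E)$ lying entirely in a small neighborhood of $1$. On such a subgroup we can choose a lift which is uniformly close to being multiplicative. Averaging will make it exactly multiplicative on a non-null part of $Y$, and by ergodicity this will be enough. The averaging is related to the self-correction of approximate homomorphisms in [BLR].

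## 3. Main technical result.

**3.1. Theorem.** *Let $W$ be a non-atomic standard probability space and let $\mathcal S$ be an ergodic nonsingular equivalence relation on $(Y,\nu)$. Then every Borel homomorphism $\varphi:L(W)\to\mathrm H^1(\mathcal S)$ lifts to a continuous homomorphism $L(W)\to\mathrm Z^1(\mathcal S)$.*

*Proof.* Let $Z=Z_\varphi$ be the abelian Polish group from 1.2(b), and write its elements as $z=(p(z),c_z)$. The homomorphism $p$ is continuous and onto, hence open. By 1.2(a), we may identify its kernel with $P(Y)$ as a topological group, so that $c_f=\partial f$ for $f\in P(Y)$.

We regard $P(Y)$ as a subgroup of $L(Y\times Y)$. The norm $\|\cdot\|_2$ is taken with respect to $\nu^2=\nu\times\nu$. Fix $\varepsilon=1/200$.

*Step 1. We may assume that there are a neighborhood $U$ of $1$ in $Z$ and a map $\rho:Z\to P(Y)$ such that, for all $z,w\in Z$, $f\in P(Y)$ and $u\in U$,*
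$$\rho(fz)=f\rho(z),\qquad\|\rho(zw)-\rho(z)\rho(w)\|_2\le\varepsilon,\qquad\|\rho(u)-1\|_2\le\varepsilon.\tag{1}$$

Choose a symmetric open neighborhood $U$ of $1$ such that $\|f-1\|_2\leq\varepsilon$ for all $f\in U^3\cap P(Y)$. Since $p(U)$ is open, there is a finite partition $W=\bigsqcup_iW_i$ such that $p(U)$ contains each group $L(W_i)$ of functions equal to $1$ outside $W_i$.

As $L(W)=\prod_iL(W_i)$, it suffices to lift $\varphi$ on each factor. Replacing $Z$ by $p^{-1}(L(W_i))$, and $U$ by its intersection with this closed subgroup, we may assume that $p(U)=L(W)$.

Choose any section $s:L(W)\to U$ of $p$, and put $\rho(z)=z\,s(p(z))^{-1}$. Both $\rho(zw)\rho(z)^{-1}\rho(w)^{-1}$ and $\rho(u)$ belong to $U^3\cap P(Y)$, which gives (1).

From now on, $D\subset Z$ is a countable dense subgroup such that $D\cap P(Y)$ is dense in $P(Y)$. Fix a Følner sequence in $D$ and a free ultrafilter on $\mathbb N$. For a bounded family $(g_w)_{w\in D}$ in an $L^\infty$ space, denote by $\mathbb M_w\,g_w$ the weak$^*$ ultralimit of its Følner averages. Define
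$$F(z)=\mathbb M_w\ \rho(zw)\overline{\rho(w)}\in L^\infty(Y\times Y),\qquad z\in D.$$

*Step 2. There are a set $\Omega\subset Y\times Y$ with $\nu^2(\Omega)\geq1-64\varepsilon$ and a homomorphism $\chi:D\to L(\Omega)$ such that:*

*(a) $\mathrm{Re}\,\big(\overline{\chi(z)}F(z)\big)\geq15/16$ on $\Omega$, for all $z\in D$;*

*(b) $\chi(f)=f|_\Omega$, for all $f\in D\cap P(Y)$;*

*(c) $\|(\chi(u)-1)1_\Omega\|_2\leq\sqrt\varepsilon$, for all $u\in D\cap U$.*

By (1), we have $\|F(z)-\rho(z)\|_2\le\varepsilon$ for $z\in D$, and $F(f)=f$ for $f\in D\cap P(Y)$. Translation invariance of $\mathbb M$ gives
$$\sum_{i,j}\alpha_i\bar\alpha_jF(z_iz_j^{-1})=\mathbb M_w\Big|\sum_i\alpha_i\rho(z_iw)\Big|^2\geq0$$
for all finite families $\alpha_i\in\mathbb C$ and $z_i\in D$. Since $D$ is countable, the function $z\mapsto F(z)(\omega)$ is positive definite for a.e. $\omega\in Y\times Y$. By Bochner's theorem, it is the Fourier transform of a probability measure $\sigma_\omega$ on $\widehat D$, which depends measurably on $\omega$.

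Let $a(\omega)$ be the largest mass of a point for $\sigma_\omega$. By Wiener's lemma, the Følner averages of $|F(z)(\omega)|^2$ converge to the sum of the squared masses of the atoms of $\sigma_\omega$. This sum is at most $a(\omega)$. Since $\|F(z)\|_2\geq1-\varepsilon$ for every $z$, dominated convergence gives
$$\int(1-a)\,d\nu^2\leq2\varepsilon.$$
Thus $\Omega=\{a\geq31/32\}$ has measure at least $1-64\varepsilon$.

For $\omega\in\Omega$, let $\chi_\omega\in\widehat D$ be the unique atom of mass greater than $1/2$. The map $\omega\mapsto\chi_\omega$ has Borel graph, so it is measurable. Put $\chi(z)(\omega)=\chi_\omega(z)$. Then $\chi$ is a homomorphism, and
$$|F(z)-\chi(z)|\leq2(1-a)\leq1/16\quad\text{on }\Omega.$$
This proves (a).

If $f\in D\cap P(Y)$, then $F(f)(\omega)=f(\omega)$ has modulus one. So $\sigma_\omega$ is concentrated on the characters which take the value $f(\omega)$ at $f$, and (b) follows. Finally,
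$$\|(F(z)-\chi(z))1_\Omega\|_2^2\leq4\int_\Omega(1-a)^2\,d\nu^2\leq\varepsilon/4.$$
Hence the left side of (c) is at most $\sqrt\varepsilon/2+2\varepsilon\leq\sqrt\varepsilon$.

*Step 3. For a.e. $(y,y',t,t')\in Y^4$ such that $\{y,y'\}\times\{t,t'\}\subset\Omega$, and for all $z\in D$,*
$$\chi(z)(y,t)\,\overline{\chi(z)(y',t)}=\chi(z)(y,t')\,\overline{\chi(z)(y',t')}.\tag{2}$$

Put $\omega_1=(y,t)$, $\omega_2=(y',t)$, $\omega_3=(y',t')$ and $\omega_4=(y,t')$. We must show that the character $\eta=\chi_{\omega_1}\bar\chi_{\omega_2}\chi_{\omega_3}\bar\chi_{\omega_4}$ is trivial.

Fix $z\in D$ and let $g_w=\rho(zw)\overline{\rho(w)}$. Since $g_w\in P(Y)$, we have
$$g_w(\omega_1)\overline{g_w(\omega_2)}g_w(\omega_3)\overline{g_w(\omega_4)}=1\quad\text{a.e.}$$
Therefore
$$|\eta(z)-1|^2\leq4\sum_{j=1}^4|\chi(z)(\omega_j)-g_w(\omega_j)|^2.$$
By Step 2(a), on $\Omega$ we have
$$\mathbb M_w|\chi(z)-g_w|^2=2-2\,\mathrm{Re}\big(\overline{\chi(z)}F(z)\big)\leq1/8.$$
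The mean $\mathbb M$ is positive and commutes with pulling back along the coordinate projections $Y^4\to Y^2$. Applying it to the preceding inequality gives $|\eta(z)-1|^2\leq2$ a.e.

As $D$ is countable, for a.e. quadruple the whole subgroup $\eta(D)\subset\mathbb T$ lies in the closed right half-plane. Such a subgroup is trivial.

*Step 4. There is $\Omega'\subset\Omega$ with $\nu^2(\Omega')>2/3$ such that $z\mapsto\chi(z)|_{\Omega'}$ is continuous for the topology which $D$ inherits from $Z$.*

Consider the subset
$$\mathcal K=\bigcap_V\overline{\mathrm{co}}^{\,w}\,\chi(D\cap V)$$
of $L^2(\Omega)$, where $V$ runs over the neighborhoods of $1$ in $Z$. It is convex and weakly compact, contains $1$, and consists of functions bounded by $1$. It is also closed under multiplication. Indeed, each $V$ contains some $V'V'$, and multiplication is separately weakly continuous on the unit ball of $L^\infty(\Omega)$.

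Let $e$ be the element of minimal $\|\cdot\|_2$ in $\mathcal K$. For $k\in\mathcal K$ we have $ek\in\mathcal K$ and $\|ek\|_2\leq\|e\|_2$, so $ek=e$ by uniqueness. In particular $e^2=e$, so $e=1_{\Omega'}$ for some $\Omega'\subset\Omega$. Step 2(c) gives $\nu^2(\Omega\setminus\Omega')\leq\varepsilon$. Thus
$$\nu^2(\Omega')\geq1-65\varepsilon>2/3.$$

If $z_n\in D$ and $z_n\to1$, then all weak cluster points of $\chi(z_n)$ lie in $\mathcal K$. Hence $\chi(z_n)e\to e$ weakly. These functions all have the same norm as $e$, so they converge to it in norm. This proves the step.

We can now extend $\chi$ to a continuous homomorphism $\chi:Z\to L(\Omega')$. By density, $\chi(f)=f|_{\Omega'}$ for all $f\in P(Y)$. Likewise, for each $z\in Z$, the identity (2) holds for a.e. quadruple with $\{y,y'\}\times\{t,t'\}\subset\Omega'$.

*Step 5. There are a non-null set $Y_0\subset Y$ and a continuous homomorphism $r:Z\to P(Y_0)$ such that $r(f)=f|_{Y_0}$ for all $f\in P(Y)$.*

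Put $\Omega'_y=\{t\mid(y,t)\in\Omega'\}$ and $Y_0=\{y\mid\nu(\Omega'_y)>2/3\}$. By Step 4, $Y_0$ is non-null. For $y,y'\in Y_0$, the set $\Omega'_y\cap\Omega'_{y'}$ has measure greater than $1/3$. By (2), for a.e. $(y,y')$ the function
$$t\mapsto\chi(z)(y,t)\overline{\chi(z)(y',t)}$$
is essentially constant on this set. Denote its value by $r(z)(y,y')$.

The sections over any three points of $Y_0$ have non-null intersection. Hence $r(z)(y,y')\,r(z)(y',y'')=r(z)(y,y'')$ a.e., which means that $r(z)\in P(Y_0)$. Clearly $r$ is a homomorphism and $r(f)=f|_{Y_0}$. It is continuous because
$$|r(z)(y,y')-1|\leq3\int_{\Omega'_y}|\chi(z)(y,t)-1|\,d\nu(t)+3\int_{\Omega'_{y'}}|\chi(z)(y',t)-1|\,d\nu(t).$$

*Step 6. The homomorphism $\varphi$ has a continuous multiplicative lift.*

By ergodicity, there is a Borel map $q:Y\to Y_0$ with $(y,q(y))\in\mathcal S$ a.e. Null sets have null preimages under $q$ and under $q\times q:\mathcal S\to\mathcal S$. So the formula
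$$\Phi(z)=\big(c_z\circ(q\times q)\big)\cdot\partial\big(r(z)\circ q\big)^{-1},$$
in which $r(z)$ is viewed as a function on $Y_0$ modulo scalars, defines a continuous homomorphism $Z\to\mathrm Z^1(\mathcal S)$.

The cocycles $c_z$ and $c_z\circ(q\times q)$ differ by the coboundary of $y\mapsto c_z(y,q(y))$. Hence $[\Phi(z)]=[c_z]=\varphi(p(z))$. For $f\in P(Y)$ we have
$$\Phi(f)=\partial(f\circ q)\,\partial(f\circ q)^{-1}=1.$$
Thus $\Phi$ factors through $Z/P(Y)=L(W)$ and gives the required lift. $\blacksquare$

## 4. Calculation of $\mathrm{Hom}(\mathrm H^1(\mathcal R),\mathrm H^1(\mathcal S))$.

We now combine Sections 2 and 3 to prove the Theorem of the Introduction.

**4.1. Theorem.** *Let $\mathcal R$ be treeable.*

*(i) The map $m\mapsto m^*$ is an isomorphism $\mathrm{Corr}(\mathcal S,\mathcal R)\simeq\mathrm{Hom}(\mathrm H^1(\mathcal R),\mathrm H^1(\mathcal S))$.*

*(ii) Let $\mathcal S$ be treeable as well. Then $\mathrm H^1(\mathcal R)$ and $\mathrm H^1(\mathcal S)$ are Borel isomorphic iff $\mathrm{Corr}(\mathcal S,\mathcal R)$ has an invertible element. In this case there are non-null sets $X_0\subset X$, $Y_0\subset Y$ and a nonsingular isomorphism $\theta:X_0\to Y_0$ such that*
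$$\mathcal R_0=\mathcal R|_{X_0}\cap(\theta\times\theta)^{-1}(\mathcal S|_{Y_0})$$
*is ergodic and has finite index in both of the intersected relations.*

*Proof.* (i) Since $\mathrm Z^1(\mathcal R)=L(E)$, Theorem 3.1 shows that every Borel homomorphism $\mathrm H^1(\mathcal R)\to\mathrm H^1(\mathcal S)$ lifts to a continuous homomorphism on cocycles. Now apply Proposition 2.4.

(ii) The equivalence follows from (i) and Proposition 1.5. Let $m\in\mathrm{Corr}(\mathcal S,\mathcal R)$ and $n\in\mathrm{Corr}(\mathcal R,\mathcal S)$ be inverse to each other. Choose invariant conull Borel sets $X'\subset X$ and $Y'\subset Y$ on which $\bar n$ and $\bar m$ are constant along classes, and put
$$C=\{(x,y)\in X'\times Y'\mid\bar m_y([x])\neq0\ \text{ and }\ \bar n_x([y])\neq0\}.$$
This Borel set is $\mathcal R\times\mathcal S$-invariant, and its sections in either direction are finite unions of classes. Since $n\circ m$ is the identity,
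$$\sum_{[x]}\bar m_y([x])\,\bar n_x([y])=1\quad\text{for a.e. }y.$$
So $C$ projects onto a conull subset of $Y$.

By the Lusin–Novikov theorem, $C$ is a countable union of graphs of partial Borel bijections. One of them, $\theta:X_0\to Y_0$, has non-null range. If $N\subset X_0$ is null and $y\in\theta(N)$, then the support of $m_y$ meets the saturation of $N$. As $m$ is a kernel, $\theta(N)$ is null. The same argument with $n$ applies to $\theta^{-1}$. Thus $X_0$ is non-null and $\theta$ is a nonsingular isomorphism.

By the description of the sections of $C$, the map $\theta$ sends each class of $\mathcal R|_{X_0}$ into finitely many $\mathcal S$-classes, and similarly for $\theta^{-1}$. So $\mathcal R_0$ has finite index in both relations.

Every non-null $\mathcal R_0$-invariant set meets a.e. class of $\mathcal R|_{X_0}$. Hence $\mathcal R_0$ has at most $[\mathcal R|_{X_0}:\mathcal R_0]$ ergodic components, and we replace $X_0$ by one of them. $\blacksquare$

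Let a non-abelian free group act freely and strongly ergodically on $(X,\mu)$, preserving $\mu$. The crossed product $M$ is then a full II$_1$ factor ([Ch]), so $\mathrm{Out}(M)$ is a Polish group.

**4.2. Corollary.** *Let $M$ and $N$ be the crossed products of two free, strongly ergodic, m.p. actions of non-abelian free groups, with orbit relations $\mathcal R$ and $\mathcal S$. If $\mathrm{Out}(M)\simeq\mathrm{Out}(N)$ as topological groups, then $\mathrm H^1(\mathcal R)\simeq\mathrm H^1(\mathcal S)$ as topological groups. Consequently, some corners of $M$ and $N$ have isomorphic subfactors of finite index.*

*Proof.* By [PV], $L^\infty(X)$ is the unique Cartan subalgebra of $M$, up to unitary conjugacy. Together with [FM], this gives an exact sequence
$$1\to\mathrm H^1(\mathcal R)\to\mathrm{Out}(M)\to\mathrm{Out}(\mathcal R)\to1.$$
The first map is continuous, and $\mathrm{Out}(\mathcal R)$ acts on $\mathrm H^1(\mathcal R)$ by transport of cocycles.

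*Claim. Every abelian normal subgroup $B$ of $\mathrm{Out}(M)$ is contained in $\mathrm H^1(\mathcal R)$.*

Let $b\in B$, and let $\alpha\in\mathrm{Aut}(\mathcal R)$ represent the image of $b^{-1}$. Write $\mathrm H^1(\mathcal R)$ additively. For $h\in\mathrm H^1(\mathcal R)$, the commutator of $b$ and $h$ is $(\alpha^*-1)h$. It belongs to $B$, so it commutes with $b$. Hence $(\alpha^*-1)^2=0$. By Proposition 2.4,
$$\delta_{[\alpha^2x]}-2\delta_{[\alpha x]}+\delta_{[x]}=0\quad\text{in }\mathbb Z[X/\mathcal R],\ \text{for a.e. }x.$$
This forces $[\alpha x]=[x]$ a.e. So $\alpha$ is inner, and the claim is proven.

The claim also holds for $N$. Hence any isomorphism $\mathrm{Out}(M)\to\mathrm{Out}(N)$ carries $\mathrm H^1(\mathcal R)$ onto $\mathrm H^1(\mathcal S)$. If it is continuous, then its restriction has closed graph, and so is an isomorphism of Polish groups.

Now apply Theorem 4.1(ii). Since $\mathcal R_0$ is ergodic, $\theta$ scales the measure by a constant. The factor $L(\mathcal R_0)$ therefore embeds with finite index in both $1_{X_0}M1_{X_0}$ and $1_{Y_0}N1_{Y_0}$. $\blacksquare$

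To get explicit examples we need relations which are not commensurable. The next lemma adapts the main argument of [Io] to finite index subrelations.

**4.3. Lemma.** *Let $\Gamma<G$ and $\Lambda<H$ be countable dense subgroups of infinite metrizable profinite groups, and let $\mathcal R,\mathcal S$ be the orbit relations of the left translation actions. Assume that $\mathcal R$ is strongly ergodic and that there are $\theta$ and $\mathcal R_0$ as in Theorem 4.1(ii). Then an open subgroup of $G$ embeds continuously into $H$.*

*Proof.* Normalize the Haar measure $\mu$ of $G$ so that $\mu(X_0)=1$.

*Claim 1. The relation $\mathcal R_0$ is strongly ergodic.*

Choose Borel maps $\psi_1=\mathrm{id},\psi_2,\dots,\psi_k:X_0\to X_0$ such that, for a.e. $x$, the points $\psi_j(x)$ represent the $\mathcal R_0$-classes in the $\mathcal R|_{X_0}$-class of $x$. If the claim fails, then by [JS] the relation $\mathcal R_0$ has an asymptotically invariant sequence $(B_n)$ of any prescribed measure $\beta\in(0,1)$.

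The sets $\bigcup_j\psi_j^{-1}(B_n)$ are asymptotically invariant for $\mathcal R|_{X_0}$. Since the measures $(\psi_j)_*\mu$ are absolutely continuous, these sets have measure in $[\beta,1/2]$ if $\beta$ is small. This contradicts the strong ergodicity of $\mathcal R|_{X_0}$.

*Claim 2. For all $t$ in some open subgroup $G_0<G$, there is $\delta(t)\in H$ such that*
$$A_t=\{x\in X_0\mid xt\in X_0,\ \theta(xt)=\theta(x)\delta(t)\}$$
*has measure greater than $2/3$.*

For $x\in X_0$, put $\zeta_t(x)=\theta(x)^{-1}\theta(xt)$ if $xt\in X_0$, and $\zeta_t(x)=e$ otherwise. For $\gamma\in\Gamma$ and $\lambda\in\Lambda$, put
$$X_{\gamma,\lambda}=\{x\in X_0\mid\gamma x\in X_0,\ \theta(\gamma x)=\lambda\theta(x)\}.$$
The graphs of the maps $\gamma|_{X_{\gamma,\lambda}}$ cover $\mathcal R_0$. If $x$ and $xt$ both lie in $X_{\gamma,\lambda}$, then $\zeta_t(\gamma x)=\zeta_t(x)$. Moreover, $\mu(X_{\gamma,\lambda}\setminus X_{\gamma,\lambda}t^{-1})\to0$ as $t\to e$.

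Hence the sets $\zeta_{t_n}^{-1}(C_n)$ are asymptotically $\mathcal R_0$-invariant, for any $t_n\to e$ and any Borel sets $C_n\subset H$. If no level set of $\zeta_t$ has measure greater than $3/4$, then some set $\zeta_t^{-1}(C)$ has measure in $[1/4,3/4]$. By Claim 1, this cannot happen for $t$ close to $e$. Since also $\mu(X_0\setminus X_0t^{-1})\to0$, Claim 2 follows.

Let $s,t\in G_0$. The subsets $A_ss$ and $A_t$ of $X_0$ intersect in measure greater than $1/3$, so $A_s\cap A_ts^{-1}$ meets $A_{st}$. This gives $\delta(st)=\delta(s)\delta(t)$. The homomorphism $\delta$ is injective because $\theta$ is. It is continuous because $\zeta_t\to e$ in measure as $t\to e$. $\blacksquare$

Let $\Gamma<SL_2(\mathbb Z)$ be non-amenable and let $\mathcal P$ be a non-empty set of primes. By strong approximation, the closure $K_{\mathcal P}$ of $\Gamma$ in $\prod_{p\in\mathcal P}SL_2(\mathbb Z_p)$ is open. The action $\Gamma\curvearrowright K_{\mathcal P}$ has spectral gap by [BV], so it is strongly ergodic. See [Io, Section 1.2] for both facts.

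**4.4. Corollary.** *Let $\Gamma<SL_2(\mathbb Z)$ be free of rank $2\leq n\leq\infty$. As $\mathcal P$ varies, the Polish groups $\mathrm H^1(\Gamma\curvearrowright K_{\mathcal P})$ are pairwise non-isomorphic, and so are the Polish groups $\mathrm{Out}(L^\infty(K_{\mathcal P})\rtimes\Gamma)$.*

*Proof.* Let $p\in\mathcal P\setminus\mathcal Q$. By 4.1, 4.2 and 4.3, it suffices to show that no open subgroup of $K_{\mathcal P}$ embeds continuously into $K_{\mathcal Q}$.

Such a subgroup contains an open pro-$p$ subgroup $V$ of $SL_2(\mathbb Z_p)$. For $q\neq p$, any continuous image of $V$ in $SL_2(\mathbb Z_q)$ is a finite $p$-group. A finite $p$-group of $2\times2$ matrices in characteristic zero is monomial over the algebraic closure, hence metabelian. So every continuous image of $V$ in $K_{\mathcal Q}$ is metabelian, whereas $V$ is not solvable. $\blacksquare$

Finally, we show that finite index is needed in Theorem 4.1(ii). Scott proved in [Sco] that $\Delta=PSL(2,29)$ has non-conjugate subgroups $\Delta_0,\Delta_1$ such that $\mathbb Z[\Delta/\Delta_0]\simeq\mathbb Z[\Delta/\Delta_1]$ as $\Delta$-modules. We use this pair much as Prasad used it to produce curves with isomorphic Jacobians ([Pr]).

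**4.5. Proposition.** *Some free group of finite rank has two free, strongly ergodic, m.p. actions which are not stably orbit equivalent, but whose 1-cohomology groups are isomorphic as Polish groups.*

*Proof.* The matrices $\left(\begin{smallmatrix}1&4\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\4&1\end{smallmatrix}\right)$ generate a free group $\Gamma$ of infinite index in $SL_2(\mathbb Z)$. By [Gr], a finitely generated, non-elementary Fuchsian group of infinite covolume has finite index in its commensurator in $PGL_2(\mathbb R)$. Denote this index for $\Gamma$ by $N$.

Choose $k$ with $2^k>N(2k-1)$, and a subgroup $\Gamma_1<\Gamma$ of index $2k-1$. It is free of rank $2k$, so there is a surjection $\pi:\Gamma_1\to\Delta^k$. For $i\in\{0,1\}^k$, put
$$\Lambda_i=\pi^{-1}(\Delta_{i_1}\times\dots\times\Delta_{i_k}).$$
These are free groups of the same rank, and the $\Gamma_1$-modules $\mathbb Z[\Gamma_1/\Lambda_i]$ are all isomorphic.

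The closure $K$ of $\Gamma_1$ in $SL_2(\mathbb Z_2)$ is an open pro-$2$ group. Since $\Delta^k$ is perfect, $\ker\pi$ is dense in $K$. So each $\Lambda_i$ is dense in $K$, and acts on it freely and with spectral gap. Shapiro's lemma gives a continuous bijective homomorphism
$$\mathrm H^1\big(\Gamma_1,\mathrm{Hom}_{\mathbb Z}(\mathbb Z[\Gamma_1/\Lambda_i],L(K))\big)\to\mathrm H^1(\Lambda_i,L(K))=\mathrm H^1(\Lambda_i\curvearrowright K).$$
The target is Polish. Hence the source is a Hausdorff quotient of a Polish group, and the map is a homeomorphism. So the groups $\mathrm H^1(\Lambda_i\curvearrowright K)$ are all isomorphic.

Assume, for a contradiction, that all these actions are stably orbit equivalent, and let $\Lambda$ be one of the $\Lambda_i$. By [Io, Theorem A], a stable orbit equivalence between translation actions on profinite completions, with spectral gap, yields a continuous isomorphism between open subgroups which matches their intersections with the acting groups.

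Every automorphism of $\mathfrak{sl}_2(\mathbb Q_2)$ is a conjugation. So there are an open subgroup $K_0<K$ and elements $g_i\in PGL_2(\mathbb Q_2)$ with $g_iK_0g_i^{-1}\subset K$ and
$$g_i(\Lambda\cap K_0)g_i^{-1}=\Lambda_i\cap g_iK_0g_i^{-1}.$$
The group $\Lambda\cap K_0$ spans $M_2(\mathbb Q)$. By the Skolem–Noether theorem, $g_i\in PGL_2(\mathbb Q)$, and the equality above shows that $g_i$ commensurates $\Gamma$.

By the choice of $k$, there are $i\neq j$ with $\gamma=g_jg_i^{-1}\in\Gamma_1$. Put $K'=g_iK_0g_i^{-1}$. Then $\gamma(\Lambda_i\cap K')\gamma^{-1}\subset\Lambda_j$. Since $\ker\pi$ is dense in $K$, we have $\pi(\Lambda_i\cap K')=\pi(\Lambda_i)$. Thus $\pi(\gamma)$ conjugates $\pi(\Lambda_i)$ into $\pi(\Lambda_j)$. In a coordinate where $i$ and $j$ differ, this makes $\Delta_0$ and $\Delta_1$ conjugate, a contradiction. $\blacksquare$

*4.6. Final remarks.* (i). Amenable relations are treeable ([CFW]), so Theorem 4.1 applies to them, although their 1-cohomology is not Hausdorff. The associated flow of an ergodic subrelation of finite index is a finite extension of that of the ambient relation. Hence the Borel isomorphism class of $\mathrm H^1$ separates the types II, III$_0$, III$_\lambda$ ($0<\lambda<1$) and III$_1$. It also separates III$_\lambda$ from III$_{\lambda'}$ whenever $\log\lambda/\log\lambda'$ is irrational.

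(ii). Treeability cannot be dropped from Theorem 4.1(ii). For instance, the Bernoulli actions of all infinite perfect groups with property (T) have trivial 1-cohomology ([PoSa]).

(iii). Let $\mathcal R$ be treeable, m.p. and strongly ergodic. Taking $\mathcal S=\mathcal R$ in Theorem 4.1(i) identifies the ring of continuous endomorphisms of $\mathrm H^1(\mathcal R)$ with the opposite of the ring $\mathrm{Corr}(\mathcal R,\mathcal R)$.
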